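\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ind}{Ind}
\newcommand\pp{\mathfrak{p}}
\newcommand\qq{\mathfrak{q}}
\newcommand\mm{\mathfrak{m}}
\newcommand\LL{\mathcal{L}}
\newcommand\FF{\mathcal{F}}

\title{Generic complete intersections in the Hochschild cohomology of blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

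\maketitle

\begin{abstract}
For an arbitrary block of a finite group in characteristic $p$, we find all irreducible
components along which the Hochschild cohomology ring, taken modulo odd classes if $p$ is odd,
is generically a complete intersection. They are the components whose maximal elementary abelian
Brauer pair has an abelian defect group. We then show that the graded Hochschild cohomology ring
decides whether the defect groups of the block are abelian and, when they are, gives their
isomorphism type and the inertial index. It suffices to know the cup product in large degrees.
The proof exhibits the centre of a local block as a retract, up to extension of scalars, of a
localization of Hochschild cohomology. The classification of finite simple groups is not used.
\end{abstract}

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. Given a finite group
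$G$ and a block $B=kGb$ with defect group $D$, the \textit{Hochschild cohomology ring}
\[
 \HH^*(B)=\Ext^*_{B\otimes B^{\mathrm{op}}}(B,B)
\]
is a finitely generated graded commutative algebra. It is invariant under Morita and derived
equivalences, and its positive part is invariant under stable equivalences of Morita type, see
for instance \cite{BR22}. The basic example is the group algebra of an abelian $p$-group $P$, for
which \cite{Ho96,CS97} give
\begin{equation}
\label{eq:abelian}
 \HH^*(kP)\cong kP\otimes H^*(P,k).
\end{equation}

The Krull dimension of $\HH^*(B)$ is the $p$-rank of $D$, and R. Kessar and M. Linckelmann showed
in \cite{KL12} that its Hilbert series leaves finitely many possibilities for $D$. We are
concerned with the problem of reading from $\HH^*(B)$ whether $D$ is abelian. Criteria involving
the centre \cite{OT83} or the Lie algebra $\HH^1(B)$ \cite{LR18} single out certain nilpotent
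blocks with abelian defect groups. Ordinary cohomology cannot solve the problem, because for odd
$p$ there are non abelian $p$-groups having the cohomology ring of an abelian group \cite{We00}.
Neither can the quotient of $\HH^*(B)$ by its nilradical, which only depends on block cohomology
\cite{Li10}.

Recognizing abelian defect groups in characteristic $p$ is an old question even when the whole
algebra is given. C. Bessenrodt proved in \cite{Be89} that the modules of $B$ determine $D$ if it
is known beforehand that $D$ is abelian, and recorded in \cite[p.~14]{Be90} the question of
whether $kG$ detects the commutativity of the Sylow $p$-subgroups of $G$. Over a $p$-adic ring
one can use character heights \cite{MNST24}. Over $k$, G. Navarro and B. Sambale obtained the
following answer.

\begin{theorem*}[\cite{NS18}]
For a $p$-solvable group $G$, the algebra $kG$ determines whether the Sylow $p$-subgroups of $G$
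are abelian and, if they are, their isomorphism type.
\end{theorem*}

Their argument goes through the normal structure of $G$. Ours takes place at the generic points
of the spectrum of $\HH^*(B)$, where the nilpotent elements retain the information that ordinary
cohomology loses.

An \textit{elementary pair} of $B$ is a $B$-Brauer pair $(E,e)$ with $E$ elementary abelian. Thus
$e$ is a block idempotent of $kC_G(E)$ such that $\Br_E(b)e=e$, where $\Br_E$ is the Brauer
homomorphism. We call the pair \textit{maximal} if it is maximal among elementary pairs. By the
stratification of J. Pakianathan and S. Witherspoon \cite{PW06}, the conjugacy classes of maximal
elementary pairs index the minimal primes $\pp(E,e)$ of $R=\HH^*(B)$; we reprove this below in
the form we need. For a prime $\pp$, let $R_\pp$ be obtained from $R$ by inverting the elements
of $R^{\mathrm{even}}\setminus\pp$, and put
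\[
 \LL_\pp=\begin{cases}
 R_\pp&\text{if }p=2,\\
 R_\pp/R^{\mathrm{odd}}R_\pp&\text{if }p\text{ is odd}.
 \end{cases}
\]
When $\pp$ is minimal, $\LL_\pp$ is a commutative artinian local ring. Our first result holds for
every block and every prime $p$.

\begin{theorem}
\label{thm:ci}
Let $(E,e)$ be a maximal elementary pair of $B$, let $P\leq C_G(E)$ be a defect group of $e$ and
let $\pp=\pp(E,e)$. The ring $\LL_\pp$ is a complete intersection if and only if $P$ is abelian.
\end{theorem}

When these conditions hold, both $P$ and the order of $N_G(E,e)/C_G(E)$ can be computed from $R$
and $\pp$. Section~\ref{sec:abelian} gives the formulas and deduces the solution of the
recognition problem.

\begin{theorem}
\label{thm:recognition}
Let $B$ and $B'$ be blocks of finite groups over $k$. Suppose that, for some $n\geq1$, there is
an isomorphism of graded non unital algebras $\HH^{\geq n}(B)\cong\HH^{\geq n}(B')$. If $B$ has
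an abelian defect group $D$, then
\begin{enumerate}
 \item the defect groups of $B'$ are abelian and isomorphic to $D$, and
 \item $B$ and $B'$ have the same inertial index.
\end{enumerate}
\end{theorem}

No equivalence between $B$ and $B'$ is assumed, nor equality of their defects, and the
Gerstenhaber bracket plays no role. The theorem of \cite{NS18} quoted above is a special case,
and it needs no solvability hypothesis. Theorem~\ref{thm:recognition} does not extend to all
defect groups, since non isomorphic $2$-groups may have isomorphic group algebras \cite{GMR22}.
For odd $p$ we do recover the order of $D$, abelian or not, whenever $\LL_\pp$ is a complete
intersection for every minimal prime $\pp$.

The proofs combine a Galois descent from $C_G(E)$ to $G$, modelled on the localization theorems
of D.~Quillen \cite{Qu71} and J. Duflot \cite{Du84}, with the behaviour of complete intersections
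under retracts. We refer to \cite[Part IV]{AKO11} for Brauer pairs and fusion systems of blocks.

\section{Complete intersection components of Hochschild cohomology}
\label{sec:ci}

This section contains the proof of Theorem~\ref{thm:ci}. For an elementary pair $(E,e)$ of $B$ we
write
\[
 C=C_G(E),\qquad W=N_G(E,e)/C,\qquad R=\HH^*(B),\qquad R_e=\HH^*(kCe),
\]
and $P$ stands for a defect group of $e$. The central $p$-subgroup $E$ of $C$ is contained in
$P$. Recall that a $p$-subgroup $Q$ of $C$ satisfies $\Br_Q(e)\neq0$ exactly when it is
$C$-conjugate to a subgroup of $P$. Hence $(E,e)$ is maximal if and only if $\Omega_1(P)=E$, that
is, all elements of order $p$ in $P$ lie in $E$.

An \'etale local homomorphism preserves and reflects the complete intersection property, see
Theorem~\ref{thm:AQ}. Theorem~\ref{thm:ci} is therefore a consequence of the next two statements.

\begin{proposition}
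\label{prop:descent}
Let $(E,e)$ be a maximal elementary pair of $B$. The nilradical $\qq$ of $R_e$ is prime, and
there is a finite homomorphism of graded algebras $\beta:R\to R_e$ with the following properties,
where $\pp=\pp(E,e)=\beta^{-1}(\qq)$.
\begin{enumerate}[(i)]
 \item The ring $\LL_\qq$ is \'etale and free of rank $|W|$ over $\LL_\pp$.
 \item The Krull dimension of $R/\pp$ is the rank of $E$.
 \item The assignment $(E,e)\mapsto\pp(E,e)$ is a bijection from the set of conjugacy classes of
 maximal elementary pairs to the set of minimal primes of $R$.
\end{enumerate}
\end{proposition}

\begin{proposition}
\label{prop:retract}
In the situation of Proposition~\ref{prop:descent}, the ring $\LL_\qq$ is a complete intersection
if and only if $P$ is abelian. In that case $R_e\cong\HH^*(kP)$ as graded algebras.
\end{proposition}

We identify the algebra $\HH^*(kG)$ with $H^*(G,kG)$, where $G$ acts by conjugation \cite{SW99}.
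Then $R=H^*(G,kGb)$ and $R_e=H^*(C,kCe)$. Both are finitely generated modules over $H^*(G,k)$ by
the theorem of Evens and Venkov. For this theorem, as well as for transfers and Chern classes,
see \cite{Be91}.

\begin{lemma}
\label{lem:brauer}
Let $E$ be an elementary abelian $p$-subgroup of $G$, let $C=C_G(E)$ and let $E\leq H\leq C$.
Denote by $\pi:kG\to kC$ the linear projection with kernel $k[G\setminus C]$.
\begin{enumerate}[(i)]
 \item If $L\leq H$ does not contain $E$, the transfer $\Tr_L^H:H^*(L,kC)\to H^*(H,kC)$ is zero.
 \item Every element of $H^*(H,k[G\setminus C])$ is a sum of transfers from subgroups which do
 not contain $E$.
 \item The induced map $\pi:H^*(H,kG)\to H^*(H,kC)$ is a homomorphism of algebras.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), take $z\in E\setminus L$ and put $L_1=L\times\langle z\rangle$. As $z$ acts trivially on
$kC$, inflation along $L_1\to L$ is a section of $\res^{L_1}_L$. Since
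$\Tr_L^{L_1}\res_L^{L_1}$ is multiplication by $p$, we get $\Tr_L^{L_1}=0$, and so $\Tr_L^H=0$.

The $kH$-module $k[G\setminus C]$ is a direct sum of permutation modules $k[H/C_H(x)]$ with
$x\notin C$, and none of these stabilizers contains $E$. Thus (ii) is Shapiro's lemma.

Finally, $k[G\setminus C]$ is a $kC$-subbimodule of $kG$, so for (iii) we only have to check that
$\pi(aa')=0$ for $a,a'\in H^*(H,k[G\setminus C])$. By (ii) we may take $a=\Tr_L^H(a_0)$ with
$E\not\leq L$. Then $\pi(aa')=\Tr_L^H\pi(a_0\res_La')$, which vanishes by (i).
\end{proof}

The lemma provides a homomorphism of graded algebras
\[
 \beta_E=\pi\circ\res^G_C:\HH^*(kG)\to\HH^*(kC),
\]
equal to $\Br_E$ in degree zero. Let $S(E)$ be the quotient of $H^*(E,k)$ by its nilradical. It
is a polynomial algebra, generated in degree $1$ if $p=2$ and in degree $2$ otherwise.
Restriction to $E$ sends $H^*(C,kC)$ into the $C$-invariants of $H^*(E,kC)=H^*(E,k)\otimes kC$,
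and so it induces a homomorphism
\begin{equation}
\label{eq:theta}
 \theta:\HH^*(kC)\to S(E)\otimes Z(kC),\qquad\text{with }\theta(z)=1\otimes z\text{ for }z\in Z(kC).
\end{equation}
For an elementary pair $(E,e)$, let $\omega_e:Z(kC)\to k$ be the central character of $e$. We
define
\[
 \beta:R\to R_e,\quad\beta(a)=\beta_E(a)e,\qquad\qquad
 \varepsilon:R_e\to S(E),\quad\varepsilon=(1\otimes\omega_e)\circ\theta,
\]
and we let $\pp(E,e)$ be the kernel of $\varepsilon\beta$. This is a homogeneous prime ideal that
only depends on the conjugacy class of $(E,e)$. The map $\beta$ is $H^*(G,k)$-linear, hence
finite.

\begin{lemma}
\label{lem:nil}
The intersection of the ideals $\pp(E,e)$, taken over all maximal elementary pairs, is the
nilradical of $R$. If $(E,e)$ is maximal, the kernel of $\varepsilon$ is the nilradical of $R_e$.
\end{lemma}
\begin{proof}
An inclusion of elementary pairs $(E_1,e_1)\leq(E,e)$ gives $\omega_{e_1}=\omega_e\circ\Br_E$.
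The map $\varepsilon\beta$ of the smaller pair is therefore that of the larger one followed by
the restriction $S(E)\to S(E_1)$, and $\pp(E,e)\subseteq\pp(E_1,e_1)$. So a homogeneous element
$a$ of the intersection lies in $\pp(E,e)$ for every elementary pair.

We show by induction on $|E|$ that $\res_Ea\in H^*(E,kG)$ is nilpotent for each elementary
abelian $p$-subgroup $E$. The element $\theta\beta_E(a)$ is killed by $1\otimes\omega_e$ for
every block $e$ of $kC_G(E)$; for the blocks with $\Br_E(b)e=0$ this holds because $a=ab$.
Consequently $\pi(\res_Ea)$ is nilpotent. By Lemma~\ref{lem:brauer}(iii) and induction, some
power $x$ of $\res_Ea$ satisfies $\pi(x)=0$ and restricts to zero on all proper subgroups of $E$.
Lemma~\ref{lem:brauer}(ii) expresses $x$ as a sum of transfers from proper subgroups, and the
projection formula gives $x^2=0$.

By a theorem of J. Carlson \cite{Ca81}, if $M$ is a finite dimensional $kG$-module, a homogeneous
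element of $\Ext^*_{kG}(M,M)$ is nilpotent as soon as its restrictions to all elementary abelian
$p$-subgroups are. Take $M=kG$ with the conjugation action. Left multiplication induces a ring
homomorphism $H^*(G,kG)\to\Ext^*_{kG}(M,M)$, which is injective because evaluation at $1$ splits
it. We conclude that $a$ is nilpotent.

If $(E,e)$ is maximal, then $\Omega_1(P)=E$ is central in $C$, and so $(E,e)$ is the only maximal
elementary pair of the block $kCe$. The second claim is the first one applied to this block.
\end{proof}

For the rest of the section $(E,e)$ is maximal and $\qq=\ker\varepsilon$. The group $W$ acts on
$R_e$ by conjugation and fixes $\beta(R)$ pointwise, and $\varepsilon$ is $W$-equivariant.

\begin{lemma}
\label{lem:mackey}
Regard $c\in R_e$ as an element of $H^*(C,kG)$. Then
\[
 \beta_E\bigl(\Tr_C^G(c)\bigr)=\sum_{g\in N_G(E)/C}{}^gc.
\]
\end{lemma}
\begin{proof}
By the Mackey formula, the left hand side is the sum over the double cosets $CgC$ of the terms
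\[
 \Tr_{L}^C\bigl(\pi\res_{L}({}^gc)\bigr),\qquad L=C\cap{}^gC.
\]
Lemma~\ref{lem:brauer}(i) disposes of those with $E\not\leq{}^gC$. If $E\leq{}^gC$, then $L$ is
the centralizer of $E$ in ${}^gC$, and $\pi\res_L({}^gc)$ is the image of ${}^gc$ under the
homomorphism $\beta_E$ attached to the group ${}^gC$. As ${}^gc={}^gc\,{}^ge$, this image is a
multiple of $\Br_E({}^ge)$. It therefore vanishes unless $E$ is ${}^gC$-conjugate to a subgroup
of ${}^gP$. The elements of order $p$ of ${}^gP$ lie in ${}^gE$, which is central in ${}^gC$, so
this forces $E={}^gE$. For such $g$ we have $L=C$ and the term is ${}^gc$.
\end{proof}

\begin{lemma}
\label{lem:classes}
The algebra $S(E)$ is finite over $\varepsilon(R_e)$. Moreover, there are homogeneous elements of
even degree $\zeta\in H^*(C,k)$ and $h\in R_e$ such that
\begin{enumerate}[(i)]
 \item $\zeta e\notin\qq$, and $\res_L\zeta=0$ for every $L\leq C$ which does not contain $E$;
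 \item $w(h)-h\notin\qq$ for every $w\in W\setminus\{1\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a complex linear character $\chi$ of $E$, let $y_\chi\in S(E)$ be the image of its first
Chern class. The map $\chi\mapsto y_\chi$ is additive, injective and $W$-equivariant. Write
$|C:E|=m=p^am'$ with $m'$ prime to $p$, and put $V_\chi=\Ind_E^C\chi$. As $E$ is central, the
restriction of $V_\chi$ to $E$ is a sum of $m$ copies of $\chi$. Its Chern classes, with
coefficients in $k$, thus satisfy
\[
 \varepsilon\bigl(c_i(V_\chi)e\bigr)=\binom{m}{i}y_\chi^i.
\]

Let $\zeta=\prod_{\chi\neq1}c_m(V_\chi)$. Then $\varepsilon(\zeta e)\neq0$. If $E\not\leq L$,
some $\chi\neq1$ is trivial on $E\cap L$. The restriction of $V_\chi$ to $L$ then has a trivial
summand, so its top Chern class is zero. This proves (i).

Put $h_\chi=c_{p^a}(V_\chi)e$, so that $\varepsilon(h_\chi)=m'y_\chi^{p^a}$. These elements show
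that $S(E)$ is finite over $\varepsilon(R_e)$. Since $W$ acts faithfully on $E$, for each
$w\neq1$ the linear map $x\mapsto\varepsilon(w(x)-x)$ is non zero on the span of the $h_\chi$.
The field $k$ is infinite, so some $h$ in this span avoids all their kernels.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:descent}]
Lemma~\ref{lem:nil} says that the nilradical of $R_e$ is the prime $\qq$. The extensions
$R/\pp\subseteq R_e/\qq\subseteq S(E)$ are finite, which gives (ii).

Write $A=(R_e)_\qq$. This ring is local, its maximal ideal is nil, and every element of
$R_e\setminus\qq$ is invertible in it. By Lemma~\ref{lem:classes}(ii), the Vandermonde matrix
\begin{equation}
\label{eq:vandermonde}
 \bigl(w(h)^i\bigr)_{w\in W,\ 0\leq i<|W|},
\end{equation}
whose entries are central, is invertible over $A$. Define $\tau:R_e\to R$ by
$\tau(c)=b\Tr_C^G(c)$. Multiplying the formula of Lemma~\ref{lem:mackey} by $e$ we obtain
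\begin{equation}
\label{eq:trace}
 \beta\tau(c)=\sum_{w\in W}w(c).
\end{equation}
The elements $w(\zeta e)$ are units of $A$, so the sums $\sum_ww(\zeta e)w(h)^i$ cannot all lie
in $\qq$. Choose $c_0=\zeta h^i$ such that $\sigma=\sum_ww(c_0)\notin\qq$, and put
$s=\tau(c_0)$. Then $\beta(s)=\sigma$, and $s$ belongs to
$\Sigma=R^{\mathrm{even}}\setminus\pp$.

We claim that $\beta$ induces an isomorphism $R_\pp\cong A^W$. First, let
$t\in R_e^{\mathrm{even}}\setminus\qq$ and $N=\prod_ww(t)$. By \eqref{eq:trace}, $t$ divides
$N\sigma=\beta\tau(Nc_0)$, which lies in $\beta(\Sigma)$. Hence $A$ is the localization of the
$R$-module $R_e$ at $\Sigma$. Next, $\zeta$ annihilates $H^*(C,k[G\setminus C])$ by
Lemmas~\ref{lem:brauer}(ii) and~\ref{lem:classes}(i). For $a\in R$ it follows that
\[
 as=b\Tr_C^G\bigl(\res_C(a)\,c_0\bigr)=\tau\bigl(\beta(a)c_0\bigr).
\]
Thus $s$ annihilates $\ker\beta$, and $R_\pp\to A^W$ is injective. Last, by \eqref{eq:trace} its
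image contains $\sum_ww(x)$ for every $x\in A$. Each $y\in A^W$ is such a sum, with
$x=y\sigma^{-1}c_0$. The claim is proved.

For $x\in A$, the invertibility of \eqref{eq:vandermonde} means that the system
\[
 w(x)=\sum_{i=0}^{|W|-1}a_i\,w(h)^i,\qquad w\in W,
\]
has a unique solution in $A$. By uniqueness the $a_i$ are $W$-invariant, and they are odd if $x$
is odd. Therefore $A=R_\pp[T]/(F)$, where $F=\prod_w(T-w(h))$ and $T$ corresponds to $h$, and
likewise $\LL_\qq=\LL_\pp[T]/(F)$. As $F'(h)$ is a unit, (i) follows.

The maximal ideal of $R_\pp\subseteq A$ is nil, so $\pp$ is a minimal prime. By
Lemma~\ref{lem:nil}, all minimal primes arise in this way. Suppose that $(E_1,e_1)$ is a maximal
elementary pair with $\pp(E_1,e_1)=\pp$. Then $\res_{E_1}s\neq0$. By the Mackey formula some
${}^g\zeta$ has a non zero restriction to $E_1\cap{}^gC$, and so ${}^gE\leq E_1$. By symmetry $E$
and $E_1$ are conjugate, and we may assume that they are equal. Now $\beta_E(s)e_1\neq0$, and
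Lemma~\ref{lem:mackey} shows that $e_1={}^ge$ for some $g\in N_G(E)$. This gives (iii).
\end{proof}

Two known results enter the proof of Proposition~\ref{prop:retract}. The first concerns the
Andr\'e--Quillen homology $D_2(L/k;M)$ of a commutative $k$-algebra $L$ with coefficients in an
$L$-module $M$. Its use in the study of algebra retracts is classical, see \cite{AI03}.

\begin{theorem}[\cite{An74}]
\label{thm:AQ}
Let $L$ be a commutative noetherian local $k$-algebra and let $K$ be an extension of its residue
field.
\begin{enumerate}[(i)]
 \item The ring $L$ is a complete intersection if and only if $D_2(L/k;K)=0$.
 \item If $L_0\to L$ is an \'etale homomorphism of $k$-algebras, then
 $D_2(L_0/k;K)\to D_2(L/k;K)$ is bijective.
 \item The base change map $D_2(L/k;K)\to D_2(K\otimes_kL/K;K)$ is bijective.
\end{enumerate}
\end{theorem}

Part (i) is often stated as the vanishing of $D_3(\kappa/L;\kappa)$, where $\kappa$ is the
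residue field of $L$. The two forms agree by the Jacobi--Zariski sequence of $k\to L\to\kappa$,
since the homology of a field extension vanishes in degrees at least $2$.

\begin{theorem}[\cite{Pu88},\cite{OT83}]
\label{thm:nilpotent}
Let $\Lambda$ be a block of a finite group over $k$ with defect group $P$.
\begin{enumerate}[(i)]
 \item If $\Lambda$ is nilpotent, then it is Morita equivalent to $kP$.
 \item The block $\Lambda$ is nilpotent with $P$ abelian if and only if
 $J(\Lambda)=J(Z(\Lambda))\Lambda$, where $J$ denotes the Jacobson radical.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:retract}]
Put $\Lambda=kCe$ and $Z=Z(\Lambda)$. Suppose first that $P$ is abelian, say a product of cyclic
groups of orders $q_1,\dots,q_r>1$. For $Q\leq P$, the group $N_C(Q)/C_C(Q)$ acts trivially on
$\Omega_1(Q)\leq E$. A group of automorphisms of an abelian $p$-group with this property is a
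$p$-group, so $\Lambda$ is nilpotent. Theorem~\ref{thm:nilpotent}(i) and \eqref{eq:abelian} give
\[
 R_e\cong\HH^*(kP)\cong k[x_1,\dots,x_r]/(x_1^{q_1},\dots,x_r^{q_r})\otimes H^*(P,k).
\]
Each cyclic factor of order $2$ contributes to $H^*(P,k)$ a polynomial generator of degree $1$.
Any other factor contributes a polynomial generator of degree $2$ and a generator of degree $1$
with square zero. If $\kappa$ is the field of fractions of the polynomial algebra $R_e/\qq$, we
find
\begin{equation}
\label{eq:local}
 \LL_\qq\cong\kappa[x_1,\dots,x_r,\xi_1,\dots,\xi_l]/(x_1^{q_1},\dots,x_r^{q_r},\xi_1^2,\dots,\xi_l^2),
\end{equation}
where $l=0$ for odd $p$ and $l=\#\{i:q_i>2\}$ for $p=2$. This ring is a complete intersection.

Conversely, suppose that $\LL_\qq$ is a complete intersection. Let $K$ be the field of fractions
of $S(E)$. The algebra $Z$ is local with residue field $k$, so $K\otimes Z$ is local with residue
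field $K$. The map $\theta$ of \eqref{eq:theta} sends $R_e\setminus\qq$ to units of $K\otimes Z$,
and for odd $p$ it kills the elements of odd degree. Since $Z$ is the degree zero part of $R_e$,
we obtain local homomorphisms of $k$-algebras
\[
 Z\longrightarrow\LL_\qq\overset{\theta}{\longrightarrow}K\otimes Z
\]
whose composite is $z\mapsto1\otimes z$. They induce maps
\[
 D_2(Z/k;K)\longrightarrow D_2(\LL_\qq/k;K)\longrightarrow D_2(K\otimes Z/K;K).
\]
By Theorem~\ref{thm:AQ} the composite is bijective and the middle term is zero. Hence $Z$ is a
complete intersection. In particular it is Gorenstein, and its socle has dimension one.

The algebra $\Lambda$ is symmetric, so the $Z$-module $Z$ is the $k$-dual of
$\Lambda/[\Lambda,\Lambda]$, where $[\Lambda,\Lambda]$ is the linear span of the commutators. The
socle of $Z$ is then dual to $\overline\Lambda/[\overline\Lambda,\overline\Lambda]$, where
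$\overline\Lambda=\Lambda/J(Z)\Lambda$. Let $\Gamma$ be the basic algebra of $\overline\Lambda$.
By Morita invariance, $\Gamma/[\Gamma,\Gamma]$ has dimension one. It maps onto
$\Gamma/J(\Gamma)$, so $\Gamma=k\oplus J(\Gamma)$. This implies
$[\Gamma,\Gamma]\subseteq J(\Gamma)^2$, whence $J(\Gamma)=J(\Gamma)^2$ and $J(\Gamma)=0$. We have
shown that $J(\Lambda)=J(Z)\Lambda$, and $P$ is abelian by Theorem~\ref{thm:nilpotent}(ii).
\end{proof}

\section{Blocks with abelian defect groups}
\label{sec:abelian}

Theorem~\ref{thm:ci} sees the centralizer of $E$ in a defect group, and this centralizer may be
abelian when the defect group is not. To prove Theorem~\ref{thm:recognition} we also need the
order of $W$. Three lemmas precede the proof.

For a finitely generated graded domain $U$ of Krull dimension $r$ with $U^0=k$, put
\[
 \deg U=\lim_{t\to1}\,(1-t)^r\sum_{i\geq0}(\dim_kU^i)\,t^i.
\]
If $U\subseteq V$ is a finite extension of such domains and $d$ is the degree of the extension of
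their fields of fractions, then $\deg V=d\deg U$. Indeed, $V$ has a graded free $U$-submodule of
rank $d$ with torsion quotient, and the Hilbert series of that quotient has a pole of order less
than $r$ at $t=1$.

Given a minimal prime $\pp$ of $R=\HH^*(B)$, let $\mm$ be the maximal ideal of $\LL_\pp$. For
$j\geq1$, let $\nu_j(\pp)$ be the minimal number of generators of the ideal of $\LL_\pp$
generated by $\{x^{p^j}:x\in\mm\}$. Let $\nu_0(\pp)$ be the Krull dimension of $R/\pp$.

\begin{lemma}
\label{lem:formulas}
Let $(E,e)$ be a maximal elementary pair of $B$, let $\pp=\pp(E,e)$, and suppose that the defect
group $P$ of $e$ is a product of cyclic groups of orders $q_1,\dots,q_r>1$. Then
\[
 \nu_j(\pp)=\#\{i:q_i>p^j\}\quad\text{for all }j\geq0,\qquad\text{and}\qquad
 |W|=\frac{1}{2^{u}\deg(R/\pp)},
\]
where $u=\#\{i:q_i>2\}$. In particular, the numbers $\nu_j(\pp)$ and $\deg(R/\pp)$ determine $P$
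and $|W|$.
\end{lemma}
\begin{proof}
The case $j=0$ is Proposition~\ref{prop:descent}(ii). By part (i) of that proposition,
$\LL_\qq/\mm\LL_\qq$ is a local \'etale algebra of dimension $|W|$ over $\LL_\pp/\mm$, hence a
field. So $\mm$ generates the maximal ideal of $\LL_\qq$. As the Frobenius map is additive and
$\LL_\qq$ is free over $\LL_\pp$, the numbers $\nu_j(\pp)$ with $j\geq1$ can be computed in
$\LL_\qq$. In the presentation \eqref{eq:local}, the ideal in question is minimally generated by
the non zero elements among the $x_i^{p^j}$. This gives the first formula.

The extension $R/\pp\subseteq R_e/\qq$ is finite, and we have just seen that the extension of
fields of fractions has degree $|W|$. The polynomial algebra $R_e/\qq$ has $u$ generators of
degree $2$ and $r-u$ generators of degree $1$. Hence $2^{-u}=\deg(R_e/\qq)=|W|\deg(R/\pp)$.
\end{proof}

\begin{lemma}
\label{lem:truncation}
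Let $n\geq1$. The graded algebra $R^{\geq n}$ determines whether $B$ has defect zero. If $B$ has
positive defect, it also determines the set of minimal primes $\pp$ of $R$, together with the
rings $\LL_\pp$ and the numbers $\nu_j(\pp)$ and $\deg(R/\pp)$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:descent}, the Krull dimension of $R$ is the $p$-rank of a defect group.
So $B$ has defect zero exactly when $R^{\geq n}$ is nil. Assume that this is not the case, and
put $R'=k\oplus R^{\geq n}$. The degree zero parts of $R$ and $R'$ are local, so no minimal prime
of either ring contains $R^{\geq n}$. For every homogeneous $s\in R^{\geq n}$ of even degree we
have $R'[s^{-1}]=R[s^{-1}]$. It follows that $\pp\mapsto\pp'=\pp\cap R'$ is a bijection between
the sets of minimal primes, and that $R'_{\pp'}=R_\pp$, with the same even and odd parts. The
domains $R'/\pp'$ and $R/\pp$ coincide in degrees at least $n$. Their Krull dimensions are thus
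equal, and since they are positive, their degrees are equal too.
\end{proof}

Fix a maximal $B$-Brauer pair $(D,e_D)$, with fusion system $\FF$. For $E\leq D$, let $e_E$ be
the block with $(E,e_E)\leq(D,e_D)$, so that $\Aut_\FF(E)\cong N_G(E,e_E)/C_G(E)$. Every
$B$-Brauer pair is conjugate to some $(E,e_E)$ with $E$ fully $\FF$-normalized. For such $E$, the
group $C_D(E)$ is a defect group of $e_E$, and $N_D(E)/C_D(E)$ is a Sylow $p$-subgroup of
$\Aut_\FF(E)$. The \textit{inertial index} of $B$ is the order of $N_G(D,e_D)/DC_G(D)$, and it is
prime to $p$.

\begin{lemma}
\label{lem:group}
Let $(E,e)$ be a maximal elementary pair of $B$. The group $D$ is abelian if and only if $P$ is
abelian and $|W|$ is prime to $p$. In that case $P\cong D$ and $|W|$ is the inertial index
of~$B$.
\end{lemma}
\begin{proof}
We may assume that $E\leq D$ is fully normalized, $e=e_E$ and $P=C_D(E)$. If $|W|$ is prime to
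$p$, then $N_D(E)=P$. Since $E=\Omega_1(P)$ is characteristic in $P$, we get
$N_D(P)\leq N_D(E)=P$. A proper subgroup of a finite $p$-group is never self normalizing, so
$P=D$.

Suppose now that $D$ is abelian. Then $P=D$ and $E=\Omega_1(D)$. By the extension axiom for
$\FF$, restriction maps $\Aut_\FF(D)$ onto $\Aut_\FF(E)$. Its kernel is a $p$-group, because it
acts trivially on $\Omega_1(D)$. The order of $\Aut_\FF(D)$ is the inertial index, which is prime
to $p$, so the kernel is trivial.
\end{proof}

We can now prove Theorem~\ref{thm:recognition}. If one of the blocks has defect zero, then so
does the other by Lemma~\ref{lem:truncation}, and both inertial indices equal $1$. Assume that
both have positive defect.

Choose a maximal elementary pair $(E',e')$ of $B'$, and let $P'$, $W'$ and $\pp'$ be the groups
and the minimal prime attached to it. By Lemma~\ref{lem:truncation}, the given isomorphism
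matches $\pp'$ with a minimal prime $\pp$ of $\HH^*(B)$ that has an isomorphic ring $\LL_\pp$,
the same numbers $\nu_j$ and the same degree. By Proposition~\ref{prop:descent}(iii) we have
$\pp=\pp(E,e)$ for a maximal elementary pair $(E,e)$ of $B$. Lemma~\ref{lem:group} shows that
the corresponding group $P$ is isomorphic to $D$, and that $|W|$ is the inertial index of $B$.

Theorem~\ref{thm:ci} applied to $B$ says that $\LL_\pp$ is a complete intersection. Applied to
$B'$, it then says that $P'$ is abelian. Lemma~\ref{lem:formulas} is now available for both
blocks, and gives
\[
 P'\cong P\cong D\qquad\text{and}\qquad|W'|=|W|.
\]
In particular $|W'|$ is prime to $p$. By Lemma~\ref{lem:group}, the defect groups of $B'$ are
isomorphic to $P'$ and its inertial index is $|W'|$. This proves
Theorem~\ref{thm:recognition}.\qed

\medskip

The hypothesis of the theorem holds, for example, if $B$ and $B'$ are derived equivalent or
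stably equivalent of Morita type over $k$. To recover the statement about Sylow subgroups,
suppose that $kG\cong kH$ and that $G$ has an abelian Sylow $p$-subgroup $S$. The principal block
of $H$ is isomorphic to a block of $G$, so the Sylow $p$-subgroups of $H$ embed in $S$. They are
isomorphic to $S$ because $|G|=|H|$.

We end with a consequence for defect groups that need not be abelian.

\begin{corollary}
Let $p$ be odd, and let $B$ be a block with a defect group $D$ in which every maximal elementary
abelian subgroup has an abelian centralizer. If $B'$ is a block such that
$\HH^{\geq n}(B')\cong\HH^{\geq n}(B)$ as graded algebras for some $n\geq1$, then $B$ and $B'$
have the same defect.
\end{corollary}
\begin{proof}
We may assume that both defects are positive. Let $(E,e_E)$ be a maximal elementary pair of $B$,
with $E\leq D$ fully normalized. Then $P=C_D(E)$ and $|P|\,|W|_p=|N_D(E)|\leq|D|$, where $|W|_p$
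is the $p$-part of $|W|$. By a theorem of J. Alperin \cite{Al64}, since $p$ is odd, a subgroup
$E$ that is maximal among the normal elementary abelian subgroups of $D$ satisfies
$\Omega_1(C_D(E))=E$. For this subgroup the pair $(E,e_E)$ is maximal and equality holds. Hence
\[
 |D|=\max|P|\,|W|_p,
\]
the maximum being taken over the maximal elementary pairs. This formula uses no hypothesis on
$D$, so it is valid for $B'$ as well.

By assumption all the groups $P$ attached to $B$ are abelian. Theorem~\ref{thm:ci} and
Lemma~\ref{lem:truncation} imply the same for $B'$, and by Lemma~\ref{lem:formulas} the two
maxima are equal.
\end{proof}

\begin{thebibliography}{MNST24}

\bibitem[Al64]{Al64} J. L. Alperin, \textit{Centralizers of abelian normal subgroups of
$p$-groups}, J. Algebra \textbf{1} (1964), 110--113.

\bibitem[An74]{An74} M. Andr\'e, \textit{Homologie des alg\`ebres commutatives}, Grundlehren
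Math. Wiss. \textbf{206}, Springer, 1974.

\bibitem[AKO11]{AKO11} M. Aschbacher, R. Kessar and B. Oliver, \textit{Fusion systems in algebra
and topology}, London Math. Soc. Lecture Note Ser. \textbf{391}, Cambridge Univ. Press, 2011.

\bibitem[AI03]{AI03} L. L. Avramov and S. Iyengar, \textit{Andr\'e--Quillen homology of algebra
retracts}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{36} (2003), 431--462.

\bibitem[Ben91]{Be91} D. J. Benson, \textit{Representations and cohomology I, II}, Cambridge
Univ. Press, 1991.

\bibitem[Bes89]{Be89} C. Bessenrodt, \textit{The isomorphism type of an abelian defect group of a
block is determined by its modules}, J. London Math. Soc. (2) \textbf{39} (1989), 61--66.

\bibitem[Bes90]{Be90} C. Bessenrodt, \textit{Some new block invariants coming from cohomology},
Ast\'erisque \textbf{181--182} (1990), 11--29.

\bibitem[BR22]{BR22} B. Briggs and L. Rubio y Degrassi, \textit{Stable invariance of the
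restricted Lie algebra structure of Hochschild cohomology}, arXiv:2006.13871.

\bibitem[Ca81]{Ca81} J. F. Carlson, \textit{Complexity and Krull dimension}, Representations of
algebras (Puebla, 1980), Lecture Notes in Math. \textbf{903}, Springer, 1981, 62--67.

\bibitem[CS97]{CS97} C. Cibils and A. Solotar, \textit{Hochschild cohomology algebra of abelian
groups}, Arch. Math. \textbf{68} (1997), 17--21.

\bibitem[Du84]{Du84} J. Duflot, \textit{Localization of equivariant cohomology rings}, Trans.
Amer. Math. Soc. \textbf{284} (1984), 91--105.

\bibitem[GMR22]{GMR22} D. Garc\'ia-Lucas, L. Margolis and \'A. del R\'io, \textit{Non-isomorphic
$2$-groups with isomorphic modular group algebras}, J. Reine Angew. Math. \textbf{783} (2022),
269--274.

\bibitem[Ho96]{Ho96} T. Holm, \textit{The Hochschild cohomology ring of a modular group algebra:
the commutative case}, Comm. Algebra \textbf{24} (1996), 1957--1969.

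\bibitem[KL12]{KL12} R. Kessar and M. Linckelmann, \textit{On the Hilbert series of Hochschild
cohomology of block algebras}, J. Algebra \textbf{371} (2012), 457--461.

\bibitem[Li10]{Li10} M. Linckelmann, \textit{Hochschild and block cohomology varieties are
isomorphic}, J. London Math. Soc. (2) \textbf{81} (2010), 389--411.

\bibitem[LR18]{LR18} M. Linckelmann and L. Rubio y Degrassi, \textit{Block algebras with $\HH^1$
a simple Lie algebra}, arXiv:1611.08556.

\bibitem[MNST24]{MNST24} G. Malle, G. Navarro, A. A. Schaeffer Fry and P. H. Tiep,
\textit{Brauer's height zero conjecture}, Ann. of Math. (2) \textbf{200} (2024), 557--608.

\bibitem[NS18]{NS18} G. Navarro and B. Sambale, \textit{On the blockwise modular isomorphism
problem}, Manuscripta Math. \textbf{157} (2018), 263--278.

\bibitem[OT83]{OT83} T. Okuyama and Y. Tsushima, \textit{Local properties of $p$-block algebras
of finite groups}, Osaka J. Math. \textbf{20} (1983), 33--41.

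\bibitem[PW06]{PW06} J. Pakianathan and S. Witherspoon, \textit{Quillen stratification for
Hochschild cohomology of blocks}, with an appendix by S. F. Siegel, Trans. Amer. Math. Soc.
\textbf{358} (2006), 2897--2916.

\bibitem[Pu88]{Pu88} L. Puig, \textit{Nilpotent blocks and their source algebras}, Invent. Math.
\textbf{93} (1988), 77--116.

\bibitem[Qu71]{Qu71} D. Quillen, \textit{The spectrum of an equivariant cohomology ring I, II},
Ann. of Math. (2) \textbf{94} (1971), 549--572 and 573--602.

\bibitem[SW99]{SW99} S. F. Siegel and S. J. Witherspoon, \textit{The Hochschild cohomology ring
of a group algebra}, Proc. London Math. Soc. (3) \textbf{79} (1999), 131--157.

\bibitem[We00]{We00} T. Weigel, \textit{$p$-central groups and Poincar\'e duality}, Trans. Amer.
Math. Soc. \textbf{352} (2000), 4143--4154.

\end{thebibliography}

\end{document}
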